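\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{On the projective normality of adjoint line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C20, 14N05, 13D02}

\begin{abstract}
Ein and Lazarsfeld showed that if $A$ is a very ample divisor on a smooth
complex projective $n$-fold $X$, then $K_X+mA$ is normally generated for
$m\geq n+2$. We prove that for $n\geq 4$ no bound on $m$ depending only on
$n$ exists when $A$ is merely ample, even if $A$ is base point free. Thus
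Mukai's conjecture cannot be repaired by changing its constant, and a
question of Ein and Lazarsfeld has a negative answer. The examples
contradict a theorem of Bangere and Lacini, and we identify the step of its
proof that fails.
\end{abstract}

\maketitle

\section{Introduction}

A line bundle of degree at least $2g+1+p$ on a curve of genus $g$ satisfies
property $N_p$ (\cite{green1}). Here $N_0$ means normal generation, $N_1$
adds that the homogeneous ideal is generated by quadrics, and the higher
properties ask for linear syzygies. Mukai's conjecture, in arbitrary
dimension, predicts that $K_X+mA$ satisfies $N_p$ for $m\geq n+2+p$ whenever
$A$ is an ample divisor on a smooth complex projective $n$-fold $X$ (see
\cite[\S 4]{el}, \cite[Question 1.5]{bl}).

Ein and Lazarsfeld (\cite{el}) proved this for $A$ very ample, and Pareschi
(\cite{pa1}) showed that the section ring is then Koszul for $m\geq n+2$. In
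\cite[\S 4]{el} it is asked whether it suffices to assume that $A$ is ample
and base point free. There are positive results for several classes of
varieties, among them ruled varieties (\cite{bu}), abelian varieties
(\cite{pa2}), many surfaces (\cite{gp}) and, under further hypotheses,
varieties with nef canonical bundle (\cite{mr}). An affirmative answer in
general was published by Bangere and Lacini (\cite{bl}).

Very recently Caucci and Park (\cite{cp}) disproved Mukai's conjecture. They
found a surface on which $K_X+5A$ is not normally generated and, for each
$n\geq 3$, an $n$-fold on which $K_X+(n+2)A$ is not normally generated. In
their examples $A$ has base points, and $m$ exceeds the conjectured bound for
$N_0$ by at most one.

This leaves the qualitative part of the conjecture: is there \emph{any}
function $m(n,p)$ such that $K_X+mA$ satisfies $N_p$ for all $m\geq m(n,p)$?
For global generation a bound depending only on $n$ has been known since the
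work of Angehrn and Siu (\cite{as}; see \cite{han}, \cite{oai} for recent
improvements).

We show that for $n\geq 4$ there is no such function, already for $p=0$ and
for base point free $A$. For every $N\geq 5$ we construct in
Theorem~\ref{main} a smooth fourfold $X$ with very ample canonical bundle,
and an ample base point free divisor $A$ with $A^4=15$, such that for
$m\geq0$
$$K_X+mA \ \text{ is normally generated}\quad\Longleftrightarrow\quad 2m>N+5.$$
In Corollary~\ref{alldim} we pass to all dimensions $n\geq 4$. In
Corollary~\ref{linear} we determine the order of magnitude of the correct
bound: for base point free $A$ with $tA-K_X$ nef, it is linear in $t$.

These statements are incompatible with \cite[Theorems 1.2 and 1.4]{bl}, which
assert that for $A$ ample and base point free $K_X+mA$ satisfies $N_p$ for
$m\geq n+1+p$ and has Koszul section ring for $m\geq n+2$. In
Remark~\ref{gap} we explain which step of that argument fails. Our references
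to \cite{bl} are to the arXiv version, which is the one we have consulted.

The idea of the construction is the following. At a quotient singularity of
type $\frac12(1,1,1,1,1)$ the canonical class has index two, so a local
generator of $2K$ is not a sum of products of sections of $K$. We take a
toric variety with such singularities along a copy of $\PP^4$, and we cut it
by five equations whose restrictions $g_0,\dots,g_4$ to this $\PP^4$ have no
common zero. The complete intersection $X$ misses the singular locus.
Nevertheless the singularities leave a trace on $X$: the cokernel of the
multiplication map of $K_X+mA$ surjects onto a graded piece of the Artinian
ring $\C[y_0,\dots,y_4]/(g_0,\dots,g_4)$.

The difficulty is to make this graded piece nonzero for large $m$. In the
directions transverse to the singular locus the five equations are quadrics.
We choose quadrics with one base point, arranged in a chain, so that they are
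homogeneous for a grading in which the variables have unequal degrees. This
inequality of degrees produces the term $N$ in the bound above.

The individual tools are classical. Complete intersections avoiding the
singularities of a quotient go back to Godeaux and Serre (\cite{se}), the
behaviour of pluricanonical forms at quotient singularities is described in
\cite{re}, and the $\C^*$-action that we use defines a weighted toric flip
(cf.\ \cite{th}).

Finally, we point out that the construction does not reach dimensions two and
three. There we do not know whether a uniform bound exists.

\section{Preliminaries on multiplication maps}

We work over $\C$ and write line bundles additively. Let $X$ be a smooth
projective variety of dimension $n$ and let $L$ be an ample line bundle on
$X$. For $k\geq 2$ consider the multiplication map
\begin{equation}\label{mu}
\mu_k:H^0(X,L)\otimes H^0(X,(k-1)L)\longrightarrow H^0(X,kL).
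\end{equation}
One says that $L$ is \emph{normally generated} if all the $\mu_k$ are
surjective. Each property $N_p$ implies normal generation, and so does the
Koszul property of the ring $\bigoplus_k H^0(X,kL)$.

The map $\mu_2$ is the restriction of sections of $L\boxtimes L$ to the
diagonal $\Delta\subset X\times X$ (cf.\ \cite{green2}). If $H^1(X,L)=0$, the
K\"unneth formula gives
\begin{equation}\label{diag}
\operatorname{coker}\mu_2\cong H^1(X\times X,I_\Delta\otimes (L\boxtimes L)).
\end{equation}
If $\pi:X\to\PP^n$ is a finite morphism and $\Gamma=X\times_{\PP^n}X$, then
$\Delta\subset \Gamma$, and $\mu_2$ factors as
\begin{equation}\label{factor}
H^0(X\times X,L\boxtimes L)\stackrel{r_1}{\longrightarrow}
H^0(\Gamma,(L\boxtimes L)_{|\Gamma})\stackrel{r_2}{\longrightarrow}H^0(X,2L).
\end{equation}
The middle term equals $H^0(\PP^n,\pi_*L\otimes\pi_*L)$.

A coherent sheaf $F$ on $\PP^n$ is \emph{$r$-regular} if $H^i(F(r-i))=0$ for
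all $i>0$. By Mumford's theorem (\cite[Theorem 1.8.3]{la}), a $0$-regular
sheaf $F$ is globally generated, and
$$H^0(\OO_{\PP^n}(c))\otimes H^0(F)\longrightarrow H^0(F(c))$$
is surjective for all $c\geq0$.

The next two results are needed only for the upper bound in
Corollary~\ref{linear}. If $A$ is ample and base point free, then
$K_X+(n+2)A$ is very ample (\cite[Example 1.8.23]{la}). If $H$ is very ample
and $D$ is nef, then $K_X+(n+2)H+D$ is normally generated
(\cite[Theorem 1]{el}).

\section{Main theorem}

\begin{theorem}\label{main}
For every integer $N\geq 5$ there are a smooth projective fourfold $X$ and a
finite morphism $\pi:X\to\PP^4$ of degree $15$ such that, with
$A=\pi^*\OO_{\PP^4}(1)$, the following hold.
\begin{enumerate}
\item $K_X+mA$ is very ample for all $m\geq 0$, and $(34N-5)A-K_X$ is base
point free.
\item For $m\geq 0$, the line bundle $K_X+mA$ is normally generated if and
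only if $2m>N+5$. If $2m\leq N+5$, then already $\mu_2$ is not surjective.
\item If $5\leq m\leq (N+5)/2$, the map $\mu_2$ for $K_X+mA$ has corank
$\binom{N+9-2m}{4}$.
\end{enumerate}
\end{theorem}

By Kodaira vanishing and (\ref{diag}), the number in (3) is also the
dimension of $H^1(I_\Delta\otimes(L\boxtimes L))$ for $L=K_X+mA$.

The proof is organized as follows. We obtain $X$ from a bigraded complete
intersection ring $R$ in such a way that, for $L=K_X+mA$ and a suitable
integer $\ell$, one has $H^0(X,kL)=R_{k,k\ell}$. We then exhibit a
bihomogeneous ideal $J\subset R$ such that $R/J$ vanishes whenever the first
degree is odd. This gives a commutative diagram
\begin{equation}\label{square}
\xymatrix{
H^0(X,L)\otimes H^0(X,L)\ar[r]^-{\mu_2}\ar[d] & H^0(X,2L)\ar@{->>}[d]\\
0=(R/J)_{1,\ell}\otimes (R/J)_{1,\ell}\ar[r] & (R/J)_{2,2\ell}.}
\end{equation}
So $\mu_2$ is not surjective as soon as $(R/J)_{2,2\ell}\neq 0$. The following
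lemma will serve only to show that there is no other obstruction.

\begin{lemma}\label{regular}
Let $X$ be a smooth projective $n$-fold, $\pi:X\to\PP^n$ a finite morphism,
$A=\pi^*\OO_{\PP^n}(1)$, and $L=K_X+mA$ with $m\geq n+1$. Then for all
$j\geq1$ the sheaf $\pi_*(jL)$ is $0$-regular. In particular, for all
$c\geq0$ the map
$$H^0(\PP^n,\OO(c))\otimes H^0(X,jL)\longrightarrow H^0(X,jL+cA)$$
is surjective.
\end{lemma}

\begin{proof}
For $1\leq i\leq n$ we have $jL-iA=K_X+(j-1)L+(m-i)A$ with $m-i>0$. For
$j=1$, Kodaira vanishing shows that $\pi_*L$ is $0$-regular, hence globally
generated. Since $\pi$ is finite, $L$ is globally generated, and in
particular nef. Kodaira vanishing then applies for every $j$. The last
assertion is Mumford's theorem.
\end{proof}

We turn to the equations. On $\Aff^6$, with coordinates
$x_1,x_2,x_3,x_4,u,v$, consider the polynomials
\begin{equation}\label{chain}
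\begin{gathered}
f_0=vx_1^2,\qquad f_1=ux_1+vx_2^2,\qquad f_2=ux_2+vx_3^2,\\
f_3=ux_3+vx_4^2,\qquad f_4=ux_4 .
\end{gathered}
\end{equation}
In vector notation, $f=u\,\alpha(x)+v\,\beta(x)$, where
$$\alpha(x)=(0,x_1,x_2,x_3,x_4),\qquad \beta(x)=(x_1^2,x_2^2,x_3^2,x_4^2,0).$$

\begin{lemma}\label{null}
For $x\neq0$ the vectors $\alpha(x)$ and $\beta(x)$ are linearly independent.
Consequently the common zero locus of $f_0,\dots,f_4$ is
$\{x=0\}\cup\{u=v=0\}$, which has dimension $4$.
\end{lemma}

\begin{proof}
Number the entries from $0$ to $4$, and let $i$ be the smallest index with
$x_i\neq0$. The first nonzero entry of $\alpha(x)$ is in position $i$, and
that of $\beta(x)$ is in position $i-1$.
\end{proof}

Fix $N\geq5$ and set
$$(d_0,d_1,d_2,d_3,d_4)=(N,\,9N,\,13N,\,15N,\,16N),
\qquad\text{so that}\quad \sum_{i=0}^4d_i=54N.$$
Let $P=\C[y_0,\dots,y_4]$, and give $S=P[x_1,\dots,x_4,u,v]$ the bigrading
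$$\deg y_j=(0,1),\quad \deg x_i=(-1,d_i),\quad \deg u=(1,0),\quad
\deg v=(2,-17N).$$
Since $2d_{i+1}-17N=d_i$ for $i=0,\dots,3$, each $f_i$ is bihomogeneous of
bidegree $(0,d_i)$.

The bigrading defines an action of $T=(\C^*)^2$ on
$\Aff^{11}=\operatorname{Spec}S$. Let $\Omega\subset\Aff^{11}$ be the open set
where $x\neq0$ and $y\neq0$. For all $i,j$ the bidegrees of $x_i$ and $y_j$
form a basis of $\Z^2$, so the chart $\{x_iy_j\neq0\}$ is the product of $T$
and the slice $\{x_i=y_j=1\}$. Hence $Z=\Omega/T$ is a smooth toric variety
of dimension $9$, and $\Omega\to Z$ is a Zariski locally trivial $T$-bundle.
Forgetting first $(u,v)$ and then $x$, we get morphisms
$$Z\longrightarrow Q\longrightarrow\PP^4,$$
where $Q$ is a $\PP^3$-bundle over $\PP^4$ and $Z$ is the total space of a
vector bundle of rank two over $Q$.

On $Q$ and $Z$ we denote by $\OO(a,b)$ the line bundle whose local sections
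are the functions of bidegree $(a,b)$. It restricts to $\OO_{\PP^3}(-a)$ on
the fibres of $Q\to\PP^4$. The direct image of $\OO_Q(-1,b)$ on $\PP^4$ is
$\bigoplus_{i=1}^4\OO(b-d_i)$, and therefore
\begin{equation}\label{posQ}
\OO_Q(-1,16N)\ \text{is base point free},\qquad
\OO_Q(-1,16N+1)\ \text{is very ample}.
\end{equation}
The bidegrees of the eleven variables add up to $(-1,\,53N-17N+5)$. The
canonical divisor of a toric variety is minus the sum of the invariant prime
divisors (\cite[Theorem 8.2.3]{cls}), so
\begin{equation}\label{KZ}
K_Z=\OO_Z(1,-36N-5).
\end{equation}

\begin{proposition}\label{construction}
Let $g_i\in P$ be general forms of degree $d_i$, for $i=0,\dots,4$. Let
$$R=S/(f_0-g_0,\dots,f_4-g_4),$$
and let $X\subset Z$ be the subscheme defined by the equations $f_i=g_i$.
Then:
\begin{enumerate}
\item $X$ is a smooth irreducible fourfold, and $H^0(X,\OO_X(a,b))=R_{a,b}$
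for all $(a,b)\in\Z^2$, compatibly with multiplication;
\item the projection $X\to Q$ is a closed embedding, and $\pi:X\to\PP^4$ is
finite of degree $15$;
\item $K_X=\OO_X(1,18N-5)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\widehat X=\operatorname{Spec}R$, and let $U\subset\widehat X$ be the
open subscheme where $y\neq0$. Five general forms have no common zero in
$\PP^4$. Hence $f=g(y)\neq0$ at every point of $U$, and so
\begin{equation}\label{nonzero}
x\neq0\quad\text{and}\quad (u,v)\neq(0,0)\qquad\text{on } U.
\end{equation}
In particular $U=\widehat X\cap\Omega$, and $U\to X$ is a $T$-bundle.

Let $G=\bigoplus_{i}P_{d_i}$ be the space of all choices of $g$, and consider
$$\mathcal U=\{(z,y,g)\in\Aff^6\times(\Aff^5\setminus 0)\times G\ :\
f(z)=g(y)\}.$$
For $y\neq0$ the evaluation map $G\to\C^5$ is linear and surjective. Thus
$\mathcal U$ is a bundle of affine spaces over
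$\Aff^6\times(\Aff^5\setminus0)$, and it is smooth of dimension $6+\dim G$. By
generic smoothness, the general fibre $U$ of $\mathcal U\to G$ is either empty
or smooth of pure dimension $6$.

The scheme $\widehat X$ contains the origin and is defined by five equations
in $\Aff^{11}$, so all its components have dimension at least $6$. The closed
set $\widehat X\setminus U=\{y=0,\ f=0\}$ has dimension $4$ by
Lemma~\ref{null}. It follows that $U$ is dense, that $\widehat X$ is a
complete intersection of dimension $6$, and that $\widehat X\setminus U$ has
codimension $2$. Being Cohen--Macaulay and smooth in codimension one,
$\widehat X$ is normal.

The linear form $(a,b)\mapsto 35Na+4b$ is positive on the bidegree of every
variable. So a one-parameter subgroup of $T$ contracts $\widehat X$ to the
origin. Hence $\widehat X$ is connected and, being normal, irreducible. This
shows that $X$ is a smooth irreducible fourfold. Since $\widehat X$ is normal
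and $\widehat X\setminus U$ has codimension $2$, we have $H^0(U,\OO_U)=R$.
Taking the parts of bidegree $(a,b)$ gives $H^0(X,\OO_X(a,b))=R_{a,b}$.

(2) The equations of $X$ are $u\,\alpha(x)+v\,\beta(x)=g(y)$. By
Lemma~\ref{null}, near any point of $Q$ two of them can be solved for $u$ and
$v$ as regular functions. Thus, locally over $Q$, the variety $X$ is a closed
subscheme of a section of $Z\to Q$. So $X\to Q$ is a closed embedding, and $X$
is projective.

Suppose that a fibre of $\pi$ contains an integral curve $C$. The line bundles
$\OO_X(1,0)$ and $\OO_X(2,-17N)$ have negative degree on $C$. Their sections
$u$ and $v$ therefore vanish on $C$, contradicting (\ref{nonzero}). Hence
$\pi$ is finite. Its fibre over $[y]$ is the zero scheme in $\PP^3$ of the
section induced by $g(y)$ in the rank three bundle $E$ defined by
$$0\longrightarrow\OO_{\PP^3}(-1)\oplus\OO_{\PP^3}(-2)
\stackrel{(\alpha,\beta)}{\longrightarrow}\OO_{\PP^3}^{\oplus5}
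\longrightarrow E\longrightarrow0 .$$
The total Chern class of $E$ is $1/((1-h)(1-2h))$, where $h$ is the hyperplane
class. So $\deg\pi=c_3(E)=1+2+4+8=15$.

(3) The normal bundle of $X$ in $Z$ is $\bigoplus_{i=0}^4\OO_X(0,d_i)$. By
(\ref{KZ}) and adjunction,
$K_X=\OO_X(1,-36N-5+54N)=\OO_X(1,18N-5)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ and $\pi$ be as in Proposition~\ref{construction}. The line bundle
$A=\OO_X(0,1)$ is ample and base point free.

The line bundle $\OO_X(1,0)$ has the sections $u$ and $vx_iy_j^{17N-d_i}$, for
$1\le i\le4$ and $0\le j\le 4$. By (\ref{nonzero}) they have no common zero.
Now
$$K_X+mA=\OO_X(-1,16N+1)+2\,\OO_X(1,0)+(2N-6+m)A .$$
The first summand is very ample by (\ref{posQ}) and
Proposition~\ref{construction}(2), and for $m\geq0$ the other two are base
point free. Moreover $(34N-5)A-K_X=\OO_X(-1,16N)$ is base point free by
(\ref{posQ}). This proves (1).

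Fix $m\geq0$ and put
$$L=K_X+mA=\OO_X(1,\ell),\qquad \ell=18N+m-5,$$
so that $H^0(X,kL)=R_{k,k\ell}$. Let $J\subset R$ be the ideal generated by
$x_1,\dots,x_4$ and $u$. All the $f_i$ vanish when $x=0$, so
$$R/J=B[v],\qquad\text{where}\quad B=P/(g_0,\dots,g_4).$$
Since $v$ has bidegree $(2,-17N)$, we get for $k\geq1$
\begin{equation}\label{quotient}
(R/J)_{k,k\ell}=
\begin{cases}
0 & \text{if $k$ is odd},\\
v^{k/2}\,B_{ke/2} & \text{if $k$ is even},
\end{cases}
\end{equation}
where
$$e=2\ell+17N=53N+2m-10>0.$$
The ring $B$ is an Artinian complete intersection, with Hilbert series
$\prod_{i=0}^4(1+t+\dots+t^{d_i-1})$. This is a palindromic polynomial with
positive coefficients, of degree $\sigma=54N-5$. Since $\sigma-e=N+5-2m$, we
obtain
\begin{equation}\label{count}
\dim B_e=\dim B_{N+5-2m},\qquad\text{and}\qquad
B_e\neq0\iff 2m\leq N+5 .
\end{equation}
By (\ref{square}), (\ref{quotient}) and (\ref{count}), the map $\mu_2$ is not
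surjective if $2m\leq N+5$.

It remains to prove the converse and to compute the corank. Since $N\geq5$,
in both cases we have $m\geq5$. We claim that then
\begin{equation}\label{image}
\operatorname{im}\mu_k=J_{k,k\ell}\qquad\text{for all } k\geq2 .
\end{equation}
The image is contained in $J$ because $R_{1,\ell}\subset J$. Conversely,
$J_{k,k\ell}$ is spanned by monomials divisible by $u$ or by some $x_i$. If
such a monomial is not divisible by $u$, then it is divisible by $v$, because
its first degree $k$ is positive. So it is divisible by $u$ or by some $vx_i$.
In either case it is a product $ss'$ with
$$s\in R_{1,b},\qquad s'\in R_{k-1,b'},\qquad b+b'=k\ell .$$
If $b\geq\ell$, Lemma~\ref{regular} gives $s=\sum p_\nu s_\nu$ with
$p_\nu\in P_{b-\ell}$ and $s_\nu\in R_{1,\ell}$. Then
$ss'=\sum s_\nu\,(p_\nu s')$ lies in the image of $\mu_k$. If $b<\ell$, then
$b'>(k-1)\ell$, and the same lemma gives $s'=\sum p_\nu s'_\nu$ with
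$p_\nu\in P_{\ell-b}$ and $s'_\nu\in R_{k-1,(k-1)\ell}$. Again
$ss'=\sum (p_\nu s)\,s'_\nu$ lies in the image. This proves (\ref{image}).

Thus for $m\geq5$ the cokernel of $\mu_k$ is the space (\ref{quotient}). It
vanishes for odd $k$. It also vanishes for even $k\geq4$, since then
$ke/2\geq 106N>\sigma$. For $k=2$ it is isomorphic to $B_e$, so (2) follows
from (\ref{count}).

Finally, if $5\leq m\leq(N+5)/2$, then $0\leq N+5-2m<N$. All the $g_i$ have
degree at least $N$, so $B_{N+5-2m}=P_{N+5-2m}$. This space has dimension
$\binom{N+9-2m}{4}$, which proves (3).
\end{proof}

\begin{corollary}\label{alldim}
Let $n\geq4$ and $M\geq0$. There are a smooth projective $n$-fold $Y$ with
very ample canonical bundle and an ample base point free divisor $A_Y$ on $Y$
such that none of the line bundles $K_Y+mA_Y$ with $0\leq m\leq M$ is normally
generated. In particular, none of them satisfies any property $N_p$ or has a
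Koszul section ring. The degree $A_Y^n$ can be taken independent of $M$.
\end{corollary}

\begin{proof}
Take $(X,A)$ as in Theorem~\ref{main} with $N+5\geq2M$. For $n=4$ let $Y=X$.
For $n\geq5$ let $F\subset\PP^{n-3}$ be a smooth hypersurface of degree $n-1$,
so that $K_F=\OO_F(1)$, and set $Y=X\times F$ and $A_Y=A\boxtimes\OO_F(1)$.
Then $K_Y$ is very ample and $A_Y^n=15(n-1)\binom n4$. By the K\"unneth
formula, the map $\mu_2$ for $K_Y+mA_Y$ is the tensor product of the maps
$\mu_2$ for $K_X+mA$ and for $\OO_F(m+1)$. The first is not surjective and the
second has nonzero target, so their tensor product is not surjective.
\end{proof}

\begin{corollary}\label{linear}
For integers $n\geq4$ and $t\geq165$, consider all pairs $(Y,A_Y)$ where $Y$
is a smooth projective $n$-fold, $A_Y$ is ample and base point free, and
$tA_Y-K_Y$ is nef. Let $m_n(t)$ be the least integer such that $K_Y+mA_Y$ is
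normally generated for all these pairs and all $m\geq m_n(t)$. Then
$$\frac{t}{68}<m_n(t)\leq(n+2)(t+n+2).$$
\end{corollary}

\begin{proof}
The divisor $H=K_Y+(n+2)A_Y$ is very ample. If $m\geq(n+2)(t+n+2)$, then
$$D=mA_Y-(n+2)H=\bigl(m-(n+2)(t+n+2)\bigr)A_Y+(n+2)(tA_Y-K_Y)$$
is nef. So $K_Y+mA_Y=K_Y+(n+2)H+D$ is normally generated by the theorem of Ein
and Lazarsfeld recalled in Section 2.

For the lower bound let $N=\lfloor(t+5)/34\rfloor\geq5$, and let $(Y,A_Y)$ be
the pair built from this $N$ in the proof of Corollary~\ref{alldim}. Since
$t\geq34N-5$, Theorem~\ref{main}(1) shows that $tA_Y-K_Y$ is nef. The line
bundle $K_Y+mA_Y$ is not normally generated for $m=\lfloor(N+5)/2\rfloor$, and
this number is at least $(N+4)/2>t/68$.
\end{proof}

\begin{remark}\label{gap}
The argument for normal generation in \cite[\S 5.4]{bl} uses the factorization
(\ref{factor}), with $L=K_X+mA$ and $m\geq n+1$.

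The map $r_1$ is indeed surjective. The bundle $V=\pi_*L$ is $0$-regular by
Lemma~\ref{regular}, so the kernel $W$ of $H^0(V)\otimes\OO_{\PP^n}\to V$ is
$1$-regular. Then $W\otimes V$ is $1$-regular (\cite[Proposition 1.8.9]{la}),
and $H^1(W\otimes V)=0$. Hence, in Theorem~\ref{main}(3), it is $r_2$ that is
not surjective, contrary to \cite[Lemma 5.10]{bl}.

When $\pi$ is Galois, the proof of that lemma rests on an isomorphism between
the two pullbacks of $K_X$ to $\Gamma$. Such an isomorphism exists on each
irreducible component of $\Gamma$, but these isomorphisms need not glue. For
instance, let $\pi:\PP^2\to\PP^2$ be the Galois cover that squares the
coordinates. An isomorphism between the two pullbacks of $\OO(-3)$ would give a
nonzero section of
$$\pi_*\OO(3)\otimes\pi_*\OO(-3)=
\bigl(\OO\oplus\OO(1)^{\oplus3}\bigr)\otimes
\bigl(\OO(-3)\oplus\OO(-2)^{\oplus3}\bigr),$$
and this bundle has none.
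\end{remark}

\end{document}
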